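\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\CM}{Cohen-Macaulay}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
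\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\title{Dietz Closures and Incompatible Big Cohen-Macaulay Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Dietz closure is equal to a big \CM\ module closure. In residue characteristic $0$ or $2$, it satisfies R.G.'s Algebra Axiom exactly when it is also an algebra closure. In odd characteristic the axiom is too weak for this, and we correct it.

We then show that in characteristic $0$ and in mixed characteristic, in every dimension at least $3$, there is a normal hypersurface with no largest Dietz closure satisfying the Algebra Axiom. Its big \CM\ algebras do not form a directed family. Finally, on a normal Gorenstein complex threefold singularity, all such closures are trivial if and only if the singularity is compound Du Val. In particular, rational singularities need not be BCM-rational.
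\end{abstract}

\maketitle

\section{Introduction}

Every Noetherian local ring has a big \CM\ algebra, by theorems of Hochster and Huneke \cite{HH} and Andr\'e \cite{An}. Over a complete local domain of characteristic $p>0$, any two of these algebras map to a third \cite{D07}, and the largest closure operation they define is tight closure \cite{Ho}. In other characteristics, directedness has been proved for two special classes: algebras coming from ultraproducts \cite{DRG}, and perfectoid algebras \cite{MS}. To our knowledge, it has remained open for the class of all big \CM\ algebras.

Dietz \cite{D10} found axioms for a closure operation that characterize the existence of a big \CM\ module. R.G. \cite{RG18} added the Algebra Axiom. Her main theorem is that a local domain has a Dietz closure satisfying this axiom if and only if it has a big \CM\ algebra. Both conditions are now known to hold always, and Jiang \cite{Ji} has given an explicit such closure in mixed characteristic. It remains to compare individual closures with individual modules and algebras. The closest result is that every Dietz closure is \emph{contained} in a big \CM\ module closure \cite[Theorem 5.1]{RG16}. We prove:

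\begin{mainthm}[Theorems \ref{module} and \ref{algebra}, Propositions \ref{odd} and \ref{two}]\label{A}
Let $R$ be a local domain.
\begin{enumerate}
\item The Dietz closures on $R$ are exactly the big \CM\ module closures.
\item In residue characteristic $0$ or $2$, a Dietz closure satisfies the Algebra Axiom if and only if it is an algebra closure. In residue characteristic $p>2$, this holds with $\Sym^p$ in place of $\Sym^2$ in the axiom. If $\dim R\le2$, the algebra can be chosen big \CM.
\item For every prime $p$, some three-dimensional complete normal domain of characteristic $p$ has a Dietz closure that satisfies the Algebra Axiom and is not a big \CM\ algebra closure. For odd $p$, this closure can be chosen not to lie in tight closure.
\end{enumerate}
\end{mainthm}

The last assertion contradicts \cite[Theorem 4.3]{RG18} as stated. Remark \ref{gap} locates the problem and repairs that theorem.

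Our second result decides in which dimensions and characteristics a largest closure always exists. Its new content is the negative part.

\begin{mainthm}[Theorems \ref{incompatible} and \ref{dichotomy}]\label{B}
Fix a dimension $d$ and a characteristic $0$, $p$, or $(0,p)$. The following are equivalent.
\begin{enumerate}
\item Over every complete local domain of this dimension and characteristic, any two big \CM\ algebras map to a third.
\item Every such domain has a largest big \CM\ algebra closure.
\item Either $d\le2$ or the characteristic is $p$.
\end{enumerate}
In all other cases there is a normal hypersurface with two big \CM\ algebra closures that lie in no common Dietz closure satisfying the Algebra Axiom. One of the two algebras maps to no big \CM\ $R^+$-algebra.
\end{mainthm}

The ring $\C[[t,x,y,z]]/(x^{11}+y^{11}+z^{11})$ is an example. In mixed characteristic we also obtain big \CM\ algebras that map to no perfectoid one.

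R.G. left open whether big \CM\ algebras define only tight closure in characteristic $0$ \cite[Section 4]{RG18}. A related question is whether rational singularities are BCM-rational; see \cite[Section 3]{MS} and \cite{Ya}. The answer to both is no.

\begin{mainthm}[Theorem \ref{cdv}]\label{C}
Let $R$ be the completed local ring at a closed point of a normal Gorenstein complex threefold. Every Dietz closure on $R$ satisfying the Algebra Axiom is trivial if and only if $R$ is regular or compound Du Val. The same condition characterizes BCM-rationality.
\end{mainthm}

Section \ref{closures} proves Theorem \ref{A}. Section \ref{construction} gives a construction of big \CM\ algebras that uses divided powers and has no analogue in characteristic $p$. Sections \ref{largest} and \ref{charzero} apply it to prove Theorems \ref{B} and \ref{C}.

One case is left open. When $R$ does not have characteristic $p$ and $\dim R\ge3$, we do not know whether the algebra in Theorem \ref{A}(2) can always be chosen big \CM.

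\section{Background}

Throughout, $(R,m,k)$ is a Noetherian local domain and $U$ is its punctured spectrum. Algebras are commutative unless we say otherwise, and need not be Noetherian. A module $W$ is \emph{big \CM} if $W\ne mW$ and every system of parameters is a regular sequence on $W$. Closure operations act on submodules of finitely generated modules.

\begin{defn}
For an $R$-module $W$, the \emph{module closure} $\cl_W$ is defined as follows: $u\in N_M^{\cl_W}$ if $w\otimes u$ lies in the image of $W\otimes N\to W\otimes M$ for every $w\in W$. If $W$ is an algebra, it suffices to test $w=1$, and $\cl_W$ is an \emph{algebra closure}.
\end{defn}

\begin{defn}[\cite{D10}]
A closure operation $\cl$ is a \emph{Dietz closure} if it has the following properties.
\begin{enumerate}
\item (Functoriality) $f(N_M^\cl)\subseteq f(N)_{M'}^\cl$ for every $f:M\to M'$.
\item (Semi-residuality) If $N$ is closed in $M$, then $0$ is closed in $M/N$.
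\item (Faithfulness) $m$ is closed in $R$.
\item (Generalized Colon-Capturing) Let $x_1,\dots,x_{j+1}$ be part of a system of parameters, $j\ge0$, and let $J=(x_1,\dots,x_j)$. If $f:M\to R/J$ is onto and $f(v)=x_{j+1}+J$, then $(Rv)_M^\cl\cap\ker f\subseteq(Jv)_M^\cl$.
\end{enumerate}
\end{defn}

The first two axioms imply that $u\in N_M^\cl$ if and only if $u+N\in0_{M/N}^\cl$ \cite[Lemma 1.2]{D10}. Thus $\cl$ is determined by the submodules $0_M^\cl$. If $W$ is big \CM, then $\cl_W$ is a Dietz closure \cite[Theorem 4.2]{D10}.

\begin{notation}\label{rows}
Let $P$ have generators $e=e_1,\dots,e_n$, and let $b_1,\dots,b_n\in R^s$ be the rows of a presentation matrix $R^s\to R^n$ for $P$. By right exactness, for elements $u_i$ of any module $M$,
\begin{equation}\label{tensor}
\textstyle\sum e_i\otimes u_i=0\text{ in }P\otimes M\iff\text{some map }R^s\to M\text{ sends each }b_i\text{ to }u_i.
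\end{equation}
\end{notation}

An injective map $R\to P$, $1\mapsto e$, is \emph{$\cl$-phantom} if $b_1\in(Rb_2+\dots+Rb_n)^\cl_{R^s}$; see \cite[Lemma 2.10]{D10}. The \emph{Algebra Axiom} \cite[Axiom 3.1]{RG18} requires that $R\to\Sym^2P$, $1\mapsto e^2$, be $\cl$-phantom whenever $R\to P$ is.

We use the following standard source of big \CM\ algebras. Its second part is due to Hochster \cite{Ho}.

\begin{lemma}\label{complete}
Let $d=\dim R$, and let $T$ be an $R$-algebra with $H^d_m(T)\ne0$. If $H^i_m(T)=0$ for $i<d$, then the $m$-adic completion of $T$ is big \CM. If $d\le2$, then $T$ maps to a big \CM\ algebra without this extra hypothesis.
\end{lemma}

\begin{proof}
In the first case $T\ne mT$, and the higher Koszul homology of a system of parameters on $T$ vanishes. The parameters are then quasi-regular on $T$ \cite[Tag 062I]{St}, and \cite[Theorem 8.5.1, Corollary 8.5.3]{BH} apply. For the second case, replace $T$ by $T/H^0_m(T)$ if $d=1$, and by $H^0(U,T)$ if $d=2$.
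\end{proof}

\section{Dietz closures as module closures and algebra closures}\label{closures}

\subsection{Every Dietz closure is a big \CM\ module closure}

Fix a Dietz closure $\cl$. A \emph{pointed module} $(P,e)$ is a module with a chosen element. Maps of pointed modules preserve the chosen elements.

\begin{defn}
A pointed module $(P,e)$ is \emph{$\cl$-pure} if, for every finitely generated $M$ and every $u\in M$, the equation $e\otimes u=0$ implies $u\in0_M^\cl$.
\end{defn}

Equivalently, $M\to P\otimes M$ is injective whenever $0_M^\cl=0$. A pointed module that maps to a pure one is pure, and direct limits of pure modules are pure. Hence purity can be tested on finitely generated submodules containing $e$.

The next lemma is the elementary duality of pp-formulas \cite{Pr}, in the form we need.

\begin{lemma}\label{dual}
For each finitely generated $(P,e)$ there is a finitely generated $(P^*,e^*)$ with the following properties, where $(M,u)$ is any pointed module.
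\begin{enumerate}
\item $e\otimes u=0$ if and only if $(P^*,e^*)$ maps to $(M,u)$.
\item $e^*\otimes u=0$ if and only if $(P,e)$ maps to $(M,u)$.
\item $(P,e)$ is $\cl$-pure if and only if $e^*\in0^\cl_{P^*}$.
\item $(P^*,e^*)$ is $\cl$-pure if and only if $e\in0_P^\cl$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Notation \ref{rows}, let $P^*=R^s/(b_2,\dots,b_n)$ and let $e^*$ be the image of $b_1$. Then (1) is a case of \eqref{tensor}. We have $e^*\otimes u=0$ exactly when $b_1\otimes u+\sum_{i\ge2}b_i\otimes u_i=0$ in $R^s\otimes M$ for some $u_i$. This equation says that $u,u_2,\dots,u_n$ satisfy the relations of $P$, which proves (2).

By (1), $e\otimes e^*=0$. This gives the forward implications in (3) and (4). The converses follow from (1), (2) and Functoriality.
\end{proof}

Two consequences will be used often. First, if $0_R^\cl=0$, then a finitely generated $(P,e)$ is pure exactly when $R\to P$ is injective and phantom. Second, a finitely generated $(P,e)$ is $\cl_W$-pure exactly when it maps to $(W,z)$ for every $z\in W$. For an algebra it suffices to take $z=1$.

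The following is \cite[Proposition 3.15]{D10}. We include a short proof.

\begin{lemma}\label{modification}
Let $(P,e)$ be $\cl$-pure, let $x_1,\dots,x_{j+1}$ be part of a system of parameters, and let $J=(x_1,\dots,x_j)$. If $u\in P$ and $x_{j+1}u\in JP$, then $e$ remains pure in
\[P'=(P\oplus R^j)/R(u,-x_1,\dots,-x_j).\]
\end{lemma}

\begin{proof}
We may assume that $P$ is finitely generated, with $e_1=e$ and $e_2=u$. Let $T=R^s/(b_3,\dots,b_n)$, and let $t_1,t_2$ be the images of $b_1,b_2$. By Lemma \ref{dual}(3), $t_1\in(Rt_2)^\cl_T$.

Since $u\otimes x_{j+1}=0$ in $P\otimes R/J$, equation \eqref{tensor} gives $f:T\to R/J$ with $f(t_1)=0$ and $f(t_2)=x_{j+1}$. Extend $f$ to a surjection from $T\oplus R$, apply Generalized Colon-Capturing, and project back to $T$. This gives $t_1\in(Jt_2)^\cl_T$.

Suppose that $e\otimes v=0$ in $P'\otimes M$. Then $e\otimes v+u\otimes v'=0$ in $P\otimes M$ for some $v'$ with $Jv'=0$. By \eqref{tensor}, some map $T\to M$ sends $t_1$ to $v$ and $t_2$ to $v'$. Hence $v\in(Jv')^\cl_M=0^\cl_M$.
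\end{proof}

\begin{thm}\label{module}
For every Dietz closure $\cl$ there is a big \CM\ module $W$ with $\cl=\cl_W$. It can be chosen with an element $w$ such that $(W,w)$ is $\cl$-pure.
\end{thm}

\begin{proof}
We use the two kinds of modification from \cite[Theorem 5.1]{RG16}. The first is that of Lemma \ref{modification}. For the second, let $(P,e)$ be pure, let $z\in P$, and let $v\in0^\cl_M$. Put
\[P'=(P\oplus M^*)/R(z,-v^*).\]
Then $z\otimes v=0$ in $P'\otimes M$, by Lemma \ref{dual}(1). If $0$ is closed in $M'$, then $M'\to M^*\otimes M'$ is injective by Lemma \ref{dual}(4). So is its pushout $P\otimes M'\to P'\otimes M'$. Thus $(P',e)$ is pure.

Start from $(R,1)$. Given a pure module, well-order all the modifications of both kinds available in it, and perform them in turn, taking direct limits at limit ordinals. Repeat this countably many times, and call the direct limit $(W,w)$. It is pure.

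Since $0$ is closed in $k$, purity gives $w\notin mW$. The modifications of the first kind make $W$ big \CM. Those of the second kind give $\cl\subseteq\cl_W$. Finally, if $v\in0_M^{\cl_W}$, then $w\otimes v=0$, so purity gives $v\in0_M^\cl$.
\end{proof}

\subsection{The role of the Algebra Axiom}

\begin{thm}\label{algebra}
Let $\ell$ be the characteristic of $k$ if it is positive, and let $\ell=2$ otherwise. For a Dietz closure $\cl$ the following are equivalent.
\begin{enumerate}
\item Whenever $R\to P$, $1\mapsto e$, is $\cl$-phantom, so is $R\to\Sym^\ell P$, $1\mapsto e^\ell$.
\item $\cl=\cl_S$ for some $R$-algebra $S$.
\end{enumerate}
These conditions imply the Algebra Axiom. If they hold and $\dim R\le2$, then $S$ can be chosen big \CM.
\end{thm}

\begin{proof}
Take $(W,w)$ as in Theorem \ref{module}. Since $W$ is torsion-free, $0_R^\cl=0$, so phantom and pure mean the same thing for finitely generated modules.

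Assume (2). A pointed map $P\to S$ induces pointed maps $\Sym^nP\to S$ for all $n$. This gives (1) and the Algebra Axiom.

Assume (1). By passing to direct limits, $\Sym^\ell$ preserves purity of all pointed modules. Let $n=\ell^j$. The $j$-fold iterate of $\Sym^\ell$, applied to $W$, is the module of coinvariants $(W^{\otimes n})_G$, where $G\subseteq\mathfrak S_n$ is the $j$-fold wreath power of $\mathfrak S_\ell$. So this module is pure.

Both $|G|=(\ell!)^{(n-1)/(\ell-1)}$ and $n!$ have $\ell$-adic valuation $(n-1)/(\ell-1)$. Hence $[\mathfrak S_n:G]$ is a unit in $R$. The normalized transfer
\[v\longmapsto[\mathfrak S_n:G]^{-1}\sum_{\sigma\in G\backslash\mathfrak S_n}\sigma v\]
is a pointed map $\Sym^nW\to(W^{\otimes n})_G$. Therefore $\Sym^nW$ is pure, and so is the algebra
\[S=\Sym(W)/(w-1)=\varinjlim_n\Sym^nW.\]
Purity gives $\cl_S\subseteq\cl$. The pointed map $W\to S$ gives $\cl=\cl_W\subseteq\cl_S$.

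Now let $\dim R\le2$. Let $S'$ be $S$ modulo torsion. Put $B=H^0(U,S')$ if $\dim R=2$, and $B=S'$ otherwise. Every system of parameters is a possibly improper regular sequence on $B$.

Each finitely generated submodule of $S$ containing $1$ maps to $(W,w)$. The module $W$ is torsion-free, and it equals $H^0(U,W)$ in dimension $2$. So the same is true of each finitely generated submodule of $B$ containing $1$. Thus $(B,1)$ is pure. It follows that $B\ne mB$ and $\cl=\cl_S\subseteq\cl_B\subseteq\cl$.
\end{proof}

\subsection{Two examples in characteristic $p>0$}

In this subsection $k$ is algebraically closed of characteristic $p$.

\begin{prop}\label{odd}
Let $p$ be odd, and let $R$ be the completed anticanonical ring of $X=\PP^1_k\times\PP^1_k$. Then $R$ has a Dietz closure that satisfies the Algebra Axiom and is contained neither in tight closure nor in any big \CM\ algebra closure.
\end{prop}

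\begin{proof}
Write $p=2n+1$. The bundle $\cO(2,-1)$ has no cohomology, and $\cO(-2,1)$ has only $H^1$, of dimension $2$. Let
\[0\to\cO(-1,0)^n\to\cG\to\cO(1,-1)^{n+1}\to0\]
be the extension given by the $n\times(n+1)$ matrices $A_1=(I\ 0)$ and $A_2=(0\ I)$. The sheaf $\cA=\mathcal End(\cG)$ has a filtration whose quotients are sums of copies of $\cO(-2,1)$, $\cO$ and $\cO(2,-1)$. Hence $H^0(\cA)$ and $H^1(\cA)$ are the kernel and cokernel of
\[M_n(k)\oplus M_{n+1}(k)\to M_{n\times(n+1)}(k)^2,\qquad(\alpha,\beta)\mapsto(\alpha A_i-A_i\beta)_{i=1,2}.\]
The kernel consists of the scalars. Counting dimensions shows that the cokernel is zero.

The filtration also gives $H^1(\cA(2t,2t))=0$ for $t\ne0,-1$. The case $t=-1$ is Serre dual to the case $t=0$. So the completion $B$ of $\bigoplus_tH^0(\cA(2t,2t))$ is a maximal \CM\ $R$-module, and $\cl_B$ is a Dietz closure.

The module $B$ is also a noncommutative $R$-algebra, so $\cl_B$ can be tested on $1\in B$. A pointed map $\phi:P\to B$ gives a pointed map
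\[\Sym^2P\to B,\qquad uv\mapsto\tfrac12\bigl(\phi(u)\phi(v)+\phi(v)\phi(u)\bigr).\]
Thus $\cl_B$ satisfies the Algebra Axiom.

A splitting of $R\to B$ would give a graded splitting, and hence a map $\cA\to\cO$ sending $1$ to $1$. But $\Hom(\cA,\cO)\cong H^0(\cA)$ is spanned by the trace, and the trace of $1$ is $\operatorname{rank}\cG=p=0$. So $R\to B$ is not pure, and $\cl_B$ is nontrivial.

On the other hand, $R$ is a direct summand of a power series ring, so tight closure is trivial on $R$. Every big \CM\ algebra closure is contained in tight closure \cite[Theorem 11.1]{Ho}.
\end{proof}

\begin{remark}\label{gap}
This example contradicts \cite[Proposition 4.1, Theorem 4.3]{RG18}. The construction there needs $\Sym^{2^j}P$ to be phantom. The axiom gives this only for the $j$-fold iterate of $\Sym^2$, of which $\Sym^{2^j}P$ is a quotient.

The containment in tight closure holds over a complete local domain once $\Sym^2$ is replaced by $\Sym^p$. Indeed, then $\cl=\cl_W=\cl_S$. For a system of parameters we have $(x_1\cdots x_d)^{j-1}\notin(x_1^j,\dots,x_d^j)^\cl$ for all $j$, so $H^d_m(S)\ne0$. Thus $S$ is solid, and solid closure is tight closure \cite[Corollary 2.4, Theorem 8.6]{Ho}.
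\end{remark}

For $p=2$ the two axioms agree. The next example shows that the last sentence of Theorem \ref{algebra} does not extend to dimension $3$.

\begin{prop}\label{two}
Let $p=2$. There is a three-dimensional complete normal domain $R$ with a module-finite algebra $S$ such that $\cl_S$ is a Dietz closure but not a big \CM\ algebra closure.
\end{prop}

\begin{proof}
Let $G$ be the alternating group $A_7$. The projective cover $\Pi$ of the trivial $kG$-module has dimension $1+15+21+35=72$ \cite{Atlas}. Since $G$ has no subgroup of order $2520/72=35$, the module $\Pi$ is not of the form $k[G/H]$.

Let $N$ be the direct sum of the nontrivial simple $\mathbb F_2G$-modules. By \cite[Proposition 15]{Se}, $N\rtimes G$ acts freely on a smooth complete intersection surface. Let $X$ be the quotient of this surface by $N$. The Hochschild-Serre sequence gives $H^1(X,\cO_X)=\Hom(N,k)$. This $kG$-module, which we call $M$, is a sum of nontrivial simple modules and contains each of them.

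Let $R\subseteq S$ be the completed section rings of $X/G$ and $X$ for a sufficiently ample line bundle on $X/G$. Then $S$ is a $G$-torsor over $U$. By Serre vanishing and duality, $H^2_m(S)=M$, and it is killed by the maximal ideal $m_S$ of $S$.

Write $\Pi=kG\epsilon$ with $\epsilon$ idempotent. Then $\epsilon S$ is an $R$-module summand of $S$ containing $1$, and $H^2_m(\epsilon S)=\epsilon M=0$. So $\epsilon S$ is maximal \CM, and $\cl_S=\cl_{\epsilon S}$ is a Dietz closure.

Suppose that $\cl_S=\cl_B$ with $B$ a big \CM\ algebra. By Lemma \ref{dual} there is a pointed map $S\to B$. Likewise, each finitely generated pointed submodule of $B$ maps to $S$. Since $S$ is linearly compact, there is a pointed map $B\to S$.

Put $B'=H^0(U,B\otimes_RS)$, so that $(B')^G=B$. The map $B\to S$ gives an $S$-linear map $\lambda:B'\to S$ with $\lambda(1)=1$. By the trace pairing on $U$, the map $S\to B$ gives $b\in B'$ with $\sum_{g\in G}gb=1$. Hence taking invariants is exact on $G$-equivariant $B'$-modules. In particular, $H^2_m(B')^G=H^2_m(B)=0$.

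Let $\bar B=B'/m_SB'$, and consider the natural map $\mu:\bar B\otimes_kM\to H^2_m(B')$. Its composite with $H^2_m(\lambda)$ is $\bar\lambda\otimes1$, where $\bar\lambda:\bar B\to k$ is induced by $\lambda$. Write the elements of $\ker\mu$ in a basis of $M$, and let $J\subseteq\bar B$ be the ideal generated by their coordinates. Since $\ker\mu$ is a $G$-stable $\bar B$-submodule, $J$ is $G$-stable and lies in $\ker\bar\lambda$. So $J$ is proper. The module $(\bar B/J)\otimes M$ is a subquotient of $H^2_m(B')$, and therefore has no invariants.

Choose a maximal ideal $\mathfrak n\supseteq J$, with residue field $\kappa$, stabilizer $D$ and inertia group $H$. Passing to $\bar B/\bigcap_gg\mathfrak n$ gives $(\kappa\otimes M)^D=0$. Galois descent then gives $M^H=0$. The equation $\sum gb=1$ shows that $|H|$ is odd. Thus $k[G/H]$ is projective, and its only simple quotient is a single copy of $k$. This means $k[G/H]\cong\Pi$, a contradiction.
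\end{proof}

\section{A construction of big \CM\ algebras}\label{construction}

\begin{notation}
In this section $R$ is complete and normal of dimension $3$, and $\pi:Y\to\Spec R$ is projective and birational with $Y$ regular. Put $E=\pi^{-1}(m)$ and $Y^\circ=Y\setminus E$. Call a quasi-coherent sheaf $\cG$ \emph{deep} if $H^i_E(Y,\cG)=0$ for $i\le2$. Deep sheaves are closed under extensions, direct sums and direct limits.
\end{notation}

For a vector bundle $\cG$, the Matlis dual of $H^i_E(\cG)$ is $H^{3-i}(Y,\cG^\vee\otimes\omega_Y)$ \cite[p.~188]{Li}. In particular, $H^3_E(\cG)\ne0$ if $\cG\ne0$.

The view of $\mathbf R\Gamma(Y,\cO_Y)$ as a substitute for a \CM\ algebra goes back to Roberts \cite{Ro80}; see \cite{Sc} for a recent comparison with big \CM\ algebras. The next proof uses algebra modifications \cite{HH}, written as torsors in the manner of Brenner \cite{Br}.

\begin{prop}\label{seed}
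Let $\cA$ be a deep $\cO_Y$-algebra with $H^3_E(\cA)\ne0$. There is an $\cA$-algebra $\cB$ such that $H^1(Y,\cB)=0$ and the $m$-adic completion of $H^0(Y,\cB)$ is big \CM.
\end{prop}

\begin{proof}
Fix a finite affine cover $\{Y_a\}$, and represent each $\eta\in H^1(Y,\cA)$ by a cocycle $(\eta_{ab})$. Over each $Y_a$, adjoin to $\cA$ one variable $T_\eta$ for every $\eta$. Glue by $T_\eta\mapsto T_\eta+\eta_{ab}$. Every $\eta$ vanishes in the resulting algebra $\cA'$.

Filtered by degree, $\cA'/\cA$ has quotients that are direct sums of copies of $\cA$. Hence $\cA'$ is deep, and $H^3_E(\cA)\to H^3_E(\cA')$ is injective. Iterate, and let $\cB$ be the direct limit. It is deep, $H^3_E(\cB)\ne0$, and $H^1(Y,\cB)=0$.

The fibers of $\pi$ have dimension at most $2$, and at most $1$ over $U$. So $\cB$ has no cohomology above degree $2$, and $H^2(Y,\cB)$ is $m$-power torsion. Put $B_0=H^0(Y,\cB)$, and apply $\mathbf R\Gamma_m$ to the triangle
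\[B_0\to\mathbf R\Gamma(Y,\cB)\to H^2(Y,\cB)[-2].\]
We find that $H^i_m(B_0)=0$ for $i\le2$, and that $H^3_m(B_0)$ surjects onto $H^3_E(\cB)$. Lemma \ref{complete} finishes the proof.
\end{proof}

The algebra in the next proof is modeled on Roberts's example \cite{Ro94}, which shows that solid closure is too large in characteristic $0$.

\begin{thm}\label{kill}
Assume that $\cO_Y$ is deep. Let $\cN$ be a vector bundle on $Y$ whose restriction to $Y^\circ$ is globally generated, and put $N=H^0(Y,\cN)$. Suppose that $\xi\in H^2(Y,\cN)$ and $\zeta\in H^3_m(N)=H^2(U,N)$ have the same image in $H^2(Y^\circ,\cN)$, and that:
\begin{enumerate}
\item cup product with $\xi$ is an injection $H^1_E(\cN^\vee)\to H^3_E(\cO_Y)$;
\item either $\Q\subseteq R$, or $R$ has mixed characteristic $(0,p)$ and $\xi\in pH^2(Y,\cN)$.
\end{enumerate}
Then $\zeta$ vanishes in $H^3_m(N\otimes B)$ for some big \CM\ algebra $B$.
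\end{thm}

\begin{proof}
\emph{Step 1: an algebra that kills $\xi$.} By Serre vanishing and duality, we can choose an ample $\cL$ such that $\cN^\vee\otimes\cL$ is globally generated, $H^2(Y,\cL)=0$, and the sheaves $\cL^{-j}$ and $\cN^\vee\otimes\cL^{-j}$ are deep for all $j\ge1$. Choose an exact sequence
\[0\to\cK\to\cF\to\cN^\vee\to0,\qquad\cF=(\cL^{-1})^{\oplus r}.\]
The connecting map $H^1(Y,\cK^\vee)\to H^2(Y,\cN)$ is onto. Lift $\xi$ to a class $\kappa$, represented by a cocycle $(\kappa_{ab})$ on an affine cover. In mixed characteristic, take the cocycle to be divisible by $p$. In both cases, every value $c$ of $\kappa_{ab}$ satisfies $c^i/i!\in\cO_Y$ for all $i$.

Let $\Gamma\cK=\bigoplus_j\Gamma^j\cK\subseteq\Sym(\cK)\otimes\Q$ be the divided power algebra. The substitution $v\mapsto v+\kappa_{ab}(v)$ preserves it, because
\[\frac{(v+c)^j}{j!}=\sum_{i=0}^j\frac{c^i}{i!}\cdot\frac{v^{j-i}}{(j-i)!}.\]
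Gluing by these substitutions gives an algebra $\cA$, with an increasing filtration whose quotients are $\cA_j/\cA_{j-1}=\Gamma^j\cK$. The extension
\[0\to\cO_Y\to\cA_1\to\cK\to0\]
has class $\pm\kappa$. Hence $\kappa$ vanishes in $H^1(Y,\cK^\vee\otimes\cA)$, and $\xi$ vanishes in $H^2(Y,\cN\otimes\cA)$.

\emph{Step 2: $\cA$ is deep.} Since $\cF$ is deep, $H^0_E(\cK)=H^1_E(\cK)=0$ and $H^2_E(\cK)\cong H^1_E(\cN^\vee)$. Up to sign, the connecting map $H^2_E(\cK)\to H^3_E(\cO_Y)$ is the injection in (1). So $\cA_1$ is deep.

For $j\ge2$, differentiation gives a map
\[\partial:\Gamma^j\cF\to\Gamma^{j-1}\cF\otimes\cN^\vee,\qquad f\mapsto\sum_i\frac{\partial f}{\partial v_i}\otimes\bar v_i.\]
Here $(v_i)$ is a local basis of $\cF$, which we take to extend a basis of $\cK$. In the bases of divided monomials, the matrix of $\partial$ has entries $0$ and $1$, with exactly one $1$ in each row. Its zero columns correspond to the basis of $\Gamma^j\cK$. Thus $\ker\partial=\Gamma^j\cK$, and $\operatorname{coker}\partial$ is locally free.

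The target of $\partial$ is deep and $H^0_E(\operatorname{coker}\partial)=0$. Hence $H^0_E$ and $H^1_E$ vanish on $\operatorname{im}\partial$. The source is also deep, so $\Gamma^j\cK$ is deep.

It follows that $\cA/\cA_1$ and $\cA$ are deep, and that $H^3_E(\cA)\supseteq H^3_E(\cA_1)\ne0$.

\emph{Step 3: passing to $\zeta$.} Take $\cB$ from Proposition \ref{seed}. Put $B_0=H^0(Y,\cB)$ and $N'=H^0(Y,\cN\otimes\cB)$. Over $U$ the functor $R^1\pi_*$ is right exact, $R^1\pi_*\cB=0$, and $\cN\otimes\cB$ is a quotient of a sum of copies of $\cB$. So $\cN\otimes\cB$ has no higher direct images over $U$, and
\[H^2(Y^\circ,\cN\otimes\cB)=H^2(U,N')=H^3_m(N').\]
By Step 1, $\zeta$ vanishes in this module.

Since $R$ is normal, $\pi$ is an isomorphism outside a closed subset of $\Spec R$ of dimension at most $1$. The kernel and cokernel of $N\otimes B_0\to N'$ are supported there, so this map is an isomorphism on $H^3_m$. Take $B$ to be the completion of $B_0$.
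\end{proof}

\section{Largest big \CM\ algebra closure}\label{largest}

Let $k$ be algebraically closed. If $k$ has characteristic $0$, let $V=k[[\varpi]]$. If $k$ has characteristic $p$, let $V$ be its ring of Witt vectors, and put $\varpi=p$. Let $F\in V[x,y,z]$ be a form of degree $n\ge11$ whose reduction defines a smooth plane curve over $k$.

\begin{thm}\label{incompatible}
Let $d\ge3$ and $R=V[[x,y,z,t_4,\dots,t_d]]/(F)$. There are big \CM\ $R$-algebras $B_1,B_2$ and a module-finite extension domain $R'$ of $R$ such that:
\begin{enumerate}
\item no Dietz closure satisfying the Algebra Axiom contains both $\cl_{B_1}$ and $\cl_{B_2}$;
\item neither $B_1\otimes_RB_2$ nor $B_1\otimes_RR'$ maps to a big \CM\ $R$-algebra.
\end{enumerate}
\end{thm}

\begin{proof}
The ring $R$ is a hypersurface that is regular in codimension $1$, hence a normal domain. After a linear change of coordinates, $F(0,0,1)$ is a unit. Then $\varpi,x,y$ is part of a system of parameters. Assume that $d=3$ until Step 4.

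\emph{Step 1: a bundle on the curve.} Let $C\subseteq\PP^2_V$ be the curve $F=0$, with $L=\cO_C(1)$ and special fiber $C_k$ of genus $g$. Since $h^0(C_k,L^3)=10$, there are ten distinct points of $C_k$ on no cubic. Lift them to sections of $C$, with sum $D$. A general line bundle of degree $g-1$ on $C_k$ has no sections. Lift one to a line bundle $\Theta$ on $C$.

Put $\Lambda=\Theta\otimes L^{-3}$, trivialize it on $D$, and let $\cQ$ be the kernel of the difference map $\Lambda\oplus\cO_C\to\cO_D$. This is a rank two bundle, and its formation commutes with restriction to $C_k$. A section of $\cQ\otimes L^3$ on $C_k$ has first component zero, so its second component is a cubic through $D$. Therefore
\begin{equation}\label{nosections}
H^0(C_k,\cQ\otimes L^j)=0\qquad\text{for }j\le3.
\end{equation}

Let $\cP=\cQ^\vee$. Dualizing the projection $\cQ\to\cO_C$ gives a section $e$ of $\cP$ and an exact sequence
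\[0\to\cO_C\xrightarrow{e}\cP\to\Lambda^{-1}(D)\to0.\]
The quotient has degree $10+3n-(g-1)=10-n(n-9)/2<0$. Dualizing the inclusion $\cO_C(-D)\subseteq\cQ$ gives a map $\cP\to\cO_C(D)$ that sends $e$ to $1$.

\emph{Step 2: a resolution.} Blow up $(x,y,z)$ in $\Spec R$. The result is regular, maps to $C$, and has exceptional divisor isomorphic to $C$. Now blow up the special fiber $C_k$ of that divisor. We obtain a regular scheme $Y$ with a map $\rho:Y\to C$.

Let $Z$ be the strict transform of the first exceptional divisor. The second exceptional divisor is the closed fiber $E$, and
\[m\cO_Y=\cO_Y(-E),\qquad(x,y,z)\cO_Y=\cO_Y(-Z-E)\cong\rho^*L.\]
The surface $E$ is $\PP(\cO\oplus L)$ over $C_k$, with $\cO_E(1)=\cO_Y(-E)|_E$. For a vector bundle $G$ on $C$, any integer $j$, and $t\ge1$, we have
\begin{align*}
H^0(E,\rho^*G(j))&=\textstyle\bigoplus_{0\le i\le j}H^0(C_k,G\otimes L^i),\\
H^1(E,\rho^*G(-t))&=\textstyle\bigoplus_{0<i<t}H^0(C_k,G\otimes L^{-i}).
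\end{align*}

For a vector bundle $\cG$ on $Y$, we have $H^i_E(\cG)=\varinjlim_tH^{i-1}(Y,\cG(tE)/\cG)$. This vanishes if $H^{i-1}(E,\cG(tE)|_E)=0$ for all $t\ge1$. Hence $\rho^*G$ is deep for every line bundle $G$ of degree at most $0$. In particular, $\cO_Y$ is deep.

\emph{Step 3: the two algebras.} Let $P=H^0(Y,\rho^*\cP)$, a finitely generated module containing $e$. The algebra $\rho^*\Sym(\cP)/(e-1)$ is filtered by the deep sheaves $\rho^*(\Lambda^{-1}(D))^{\otimes j}$, $j\ge0$, beginning with $\cO_Y$. So Proposition \ref{seed} gives a big \CM\ algebra $B_2$ and a pointed map
\begin{equation}\label{second}
(P,e)\to(B_2,1).
\end{equation}

For $B_1$, choose $a\ge0$ such that $\cP\otimes L^a$ is globally generated, and put
\[\cN=(\rho^*\cP)(4E-aZ)\cong\rho^*(\cP\otimes L^a)\otimes\cO_Y((a+4)E).\]
Then $\cN$ is globally generated on $Y^\circ$. For $t\ge1$,
\[H^0(E,\cN^\vee(tE)|_E)=\textstyle\bigoplus_{0\le i\le a+4-t}H^0(C_k,\cQ\otimes L^{i-a})=0\]
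by \eqref{nosections}. Hence $H^1_E(\cN^\vee)=0$.

Since $z$ is integral over $(x,y)$, the scheme $Y$ is covered by the three open sets on which $\varpi$, $x$ or $y$ generates $\cO_Y(-E)$. Their intersection misses $Z$, so $e/(\varpi^2xy)$ is a section of $\cN$ on it. This \v Cech cocycle defines a class $\xi'\in H^2(Y,\cN)$. Put $\xi=\varpi\xi'$.

Over $Y^\circ$ our cover is the pullback of the standard cover of $U$. So $\xi$ agrees there with
\[\zeta=[e/(\varpi xy)]\in H^3_m(N),\qquad N=H^0(Y,\cN).\]
Theorem \ref{kill} gives a big \CM\ algebra $B_1$ that kills $\zeta$.

Both $N$ and $P$ contain $H^0(Y,(\rho^*\cP)(-aZ))$, with quotients supported on the curve $V(x,y,z)$. This identifies $H^3_m(N)$ with $H^3_m(P)$. Therefore, for some $j\ge1$,
\begin{equation}\label{first}
1\otimes ce\in I(B_1\otimes P),\qquad\text{where }c=(\varpi xy)^{j-1},\quad I=(\varpi^j,x^j,y^j).
\end{equation}

\emph{Step 4: higher dimension.} For $d>3$, extend $P$ to $R$, and replace $B_i$ by the $m$-adic completion of $B_i[[t_4,\dots,t_d]]$. These algebras are big \CM\ by Lemma \ref{complete}. Both \eqref{second} and \eqref{first} persist.

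\emph{Step 5: proof of (1).} Suppose that a Dietz closure $\cl$ satisfies the Algebra Axiom and contains both closures. Write $\cl=\cl_W$ with $(W,w)$ pure. By \eqref{second}, $(P,e)$ is $\cl$-pure, so it maps to $(W,w)$. By \eqref{first}, $w\otimes ce\in I(W\otimes P)$. Together these give
\[cw^2\in I\Sym^2W.\]
The Algebra Axiom makes $(\Sym^2W,w^2)$ pure. Hence $c\in I^\cl$, that is, $cW\subseteq IW$. Since $\varpi,x,y$ is a regular sequence on $W$, this forces $W=(\varpi,x,y)W$, a contradiction.

\emph{Step 6: proof of (2).} The statement about $B_1\otimes B_2$ follows from (1).

For large $r$, the bundle $L^{r-1}(-rD)$ has degree $r(n-10)-n>2g$. So there is a form $h$ of degree $r-1$ that vanishes on $rD$ and is nonzero on $C_k$. Let $\sigma^r=h$, and let $R'$ be the normalization of the domain $R[\sigma]$.

The map $\cP\to\cO_C(D)$ sends $P$ to rational functions $f$ with at most simple poles along the cone over $D$, and no other poles. For these, $(\sigma f)^r=hf^r\in R$. We obtain a pointed map $(P,e)\to(R',\sigma)$.

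Suppose that $B_1\otimes R'$ maps to a big \CM\ algebra $B$. Then \eqref{first} gives $c\sigma\in IB$, so $\sigma\in(\varpi,x,y)B$. Thus $h\in(x,y)^r\bar B$, where $\bar B=B/\varpi B$.

In the domain $k[x,y,z]/(F)$, the element $h$ satisfies its characteristic equation over $k[x,y]$:
\[h^n+c_1h^{n-1}+\dots+c_n=0.\]
Here $c_i$ is a form of degree $i(r-1)$, and $c_n\ne0$. Every term other than $c_n$ lies in $(x,y)^{n(r-1)+1}\bar B$, so $c_n$ does too. This is impossible, because $x,y$ is a regular sequence on $\bar B$ and $c_n$ is a nonzero form of degree $n(r-1)$ over $k$.
\end{proof}

\begin{remark}
Since $R'$ embeds in the absolute integral closure $R^+$, the algebra $B_1$ maps to no big \CM\ $R^+$-algebra. In mixed characteristic, every integral perfectoid big \CM\ algebra maps to one that is an $R^+$-algebra \cite[Theorem G]{MS}. So $B_1$ maps to no such perfectoid algebra either.
\end{remark}

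\begin{remark}
Step 5 uses only two closure relations, $u_i\in0^{\cl_{B_i}}_{M_i}$, where $M_1=P/IP$ and $M_2=P^*$. In $M=M_1\oplus M_2$, the union of the modules $0_M^{\cl_B}$ over all big \CM\ algebras $B$ contains $(u_1,0)$ and $(0,u_2)$, but not their sum. So this union is not a closure operation. This answers a question in \cite[Section 4]{RG18}.
\end{remark}

\begin{thm}\label{dichotomy}
The three conditions of Theorem \ref{B} are equivalent.
\end{thm}

\begin{proof}
(3) implies (1). In characteristic $p$ this is the main theorem of \cite{D07}. Let $d\le2$. A module $T$ over a complete local domain has $H^d_m(T)\ne0$ exactly when it has a nonzero map to $R$ \cite[Corollary 2.4]{Ho}. This property passes to tensor products, so Lemma \ref{complete} applies to $B_1\otimes B_2$.

(1) implies (2). Choose a set of big \CM\ algebras that realizes every closure relation realized by any such algebra. Each finite tensor product of them maps to a big \CM\ algebra. The property of mapping to a big \CM\ algebra is preserved by direct limits \cite[Lemma 3.2]{D07}. So the whole set maps to a single big \CM\ algebra, and its closure is the largest.

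(2) implies (3), by Theorem \ref{incompatible}.
\end{proof}

\section{Dietz closures satisfying the Algebra Axiom in characteristic $0$}\label{charzero}

A \CM\ local ring of dimension $d$ is \emph{BCM-rational} if $H^d_m(R)\to H^d_m(B)$ is injective for every big \CM\ algebra $B$ \cite[Definition 3.1]{MS}. A threefold singularity is \emph{compound Du Val} if some hypersurface section is Du Val.

We use a theorem of Reid \cite[Lemma 5.30, Theorem 5.35]{KM}. If a rational Gorenstein threefold singularity is neither smooth nor compound Du Val, then every resolution has a crepant divisor lying over the closed point.

\begin{thm}\label{cdv}
Let $R$ be the completed local ring at a closed point of a normal Gorenstein complex threefold. The following are equivalent.
\begin{enumerate}
\item Every Dietz closure on $R$ satisfying the Algebra Axiom is trivial.
\item $R$ is BCM-rational.
\item $R$ is regular or compound Du Val.
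\end{enumerate}
\end{thm}

\begin{proof}
(1) implies (2), because $\cl_B$ is trivial only if $R\to B$ is pure.

(2) implies (3). Assume that (3) fails. Let $Y$ be a projective resolution. By Grauert-Riemenschneider vanishing, $\cO_Y$ is deep. Let $\zeta$ generate the socle of $H^3_m(R)$.

Let $Z$ be an effective divisor supported in $E$. Then $H^0(Y,\cO_Y(Z))=R$, and the map $H^3_m(R)\to H^3_E(\cO_Y(Z))$ is Matlis dual to the inclusion
\[H^0(Y,\omega_Y(-Z))\subseteq\omega_R\cong R.\]
If this inclusion is strict, then $\zeta$ maps to zero. Its image in $H^2(Y^\circ,\cO_Y)$ is then the restriction of a class $\xi\in H^2(Y,\cO_Y(Z))$.

If $R$ is not rational, the inclusion is strict for $Z=0$. Since $H^1_E(\cO_Y)=0$, Theorem \ref{kill} applies with $\cN=\cO_Y$.

If $R$ is rational, let $Z\subseteq E$ be a crepant prime divisor. A generator of $\omega_R$ does not vanish along $Z$, so the inclusion is strict. Since $\cO_Y$ is deep,
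\[H^1_E(\cO_Y(-Z))\cong H^0(Z,\cO_Z)=\C.\]
Let $\delta$ be the boundary of $1\in H^0(Y^\circ,\cO_Y(-Z))$. The cup product of $\delta$ with $\xi$ is the image of $\zeta$ in $H^3_E(\cO_Y)$. This image is nonzero because $R$ is rational. Hence Theorem \ref{kill} applies with $\cN=\cO_Y(Z)$.

In both cases some big \CM\ algebra kills $\zeta$, so (2) fails.

(3) implies (1). Choose parameters $h,x,y$ with $R/hR=A^G$, where $A$ is a power series ring in two variables and $G$ is finite. Let $u$ generate the socle of $R/(h,x,y)$. Suppose that $\cl$ is a nontrivial Dietz closure satisfying the Algebra Axiom. By Theorems \ref{module} and \ref{algebra}, $\cl=\cl_W=\cl_S$, with $W$ a big \CM\ module and $S$ an algebra.

The map $R\to S$ is not pure. Since $R$ is Gorenstein, $S$ kills the socle of $H^3_m(R)$. So $u(hxy)^{j-1}\in(h^j,x^j,y^j)^\cl$ for some $j$. As $h,x,y$ is regular on $W$, we get $u\in(h,x,y)^\cl$. Thus $u\in(x,y)T$, where $T=S/hS$.

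Using $W$ again, $(xy)^{j-1}\notin(h,x^j,y^j)^\cl$ for all $j$. Hence $H^2_m(T)\ne0$. Now $T$ is a direct summand of $T\otimes_{A^G}A$. By Lemma \ref{complete}, the latter maps to a big \CM\ $A$-algebra, which is faithfully flat because $A$ is regular. Therefore $u\in(x,y)A\cap A^G=(x,y)A^G$, a contradiction.
\end{proof}

\begin{eg}
The cone $R=\C[[x,y,z,w]]/(x^3+y^3+z^3+w^3)$ is a rational singularity. It has multiplicity $3$, so it is not compound Du Val. Hence
\[w^2\in(x,y,z)B\]
for some big \CM\ algebra $B$. The reductions of this cone modulo large primes are $F$-rational, so $(x,y,z)$ is tightly closed. Thus, in characteristic $0$, big \CM\ algebra closures need not lie in tight closure, even on parameter ideals.
\end{eg}

\end{document}
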